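\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\hq}{/\!\!/}
\newcommand{\vare}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Stable homology of anisotropic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in a range of degrees growing linearly with the dimension, the homology of the rational points of a spin or special unitary group, taken relative to the topology of its real points, does not depend on the defining form. This determines the Schur multipliers of anisotropic spin groups in at least $14$ variables over number fields, and proves the Friedlander--Milnor conjecture for the compact classical groups in the stable range.
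\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a Lie group and let $\Gamma\subset G$ be a subgroup, which we equip with the discrete topology. The difference between the homology of $\Gamma$ and that of the classifying space $BG$ is measured by the homotopy fibre of $B\Gamma\to BG$. This fibre is the {\em homotopy quotient}
\[
G\hq\Gamma=(E\Gamma\times G)/\Gamma .
\]
We are interested in two cases. In the first, $\Gamma=\bG(K)$ is the group of rational points of a simply connected simple group over a number field, and $G$ is its group of real points. In the second, $\Gamma$ is all of $G$.

The real cohomology of $\bG(K)$ was determined by Borel and Yang~\cite{BY}. The group $H_1(\bG(K))$ is governed by the Margulis--Platonov conjecture, whose study goes back to Kneser~\cite{Kneser} and for which a proof has recently appeared in~\cite{OpenAI}. The Schur multiplier $H_2(\bG(K))$ was computed for split groups by Moore~\cite{Moore} and Matsumoto~\cite{Matsumoto}, following Steinberg, and was studied for quasi-split groups by Deodhar~\cite{Deodhar}. These computations start from unipotent subgroups, and an anisotropic group has none. For anisotropic groups there are constructions of central extensions~\cite{BD}, and results on the topological central extensions of adele groups~\cite{PR}, but these do not bound $H_2(\bG(K))$ from above. There are also stability theorems for definite orthogonal groups~\cite{Vogtmann,Collinet}, which do not identify the stable homology.

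The situation for $\Gamma=G$ is similar. The Friedlander--Milnor conjecture~\cite{Milnor} asserts that $B\Gamma\to BG$ induces an isomorphism on homology with finite coefficients. Suslin~\cite{Suslin} proved it stably for general linear groups, and Karoubi~\cite{Karoubi} deduced it stably for the isometry groups of hyperbolic forms. For the compact classical groups, Sah~\cite{Sah} proved homological stability and treated degree two; see also~\cite{DPS} for degree three. We are not aware of a proof of the stable conjecture for these groups in all degrees.

This paper reduces both problems, in a stable range, to the case of a hyperbolic form. The setting is as follows. Let $K$ be a number field with at least one real place, or let $K=\R$. Write $K_\infty$ for the product of the real completions of $K$. Let $D$ be $K$, a quadratic field extension of $K$, or a quaternion division algebra over $K$, with its standard involution. By a {\em space} we mean a finite dimensional right $D$-vector space $V$ with a nondegenerate hermitian form; if $D=K$ this is a quadratic space. Subspaces are understood to be nondegenerate. Put
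\[
\bG_V=\begin{cases}\Spin(V)&\text{if $K$ is a number field and $D=K$,}\\
\SU(V)&\text{if $K$ is a number field and $D\neq K$,}\\
\text{the full isometry group of $V$}&\text{if $K=\R$.}\end{cases}
\]
Let $\Gamma_V$ be the discrete group $\bG_V(K)$, let $G_V$ be the Lie group $\bG_V(K_\infty)$, and define
\[
F(V)=G_V\hq\Gamma_V .
\]
An inclusion $W\subset V$ induces a map $F(W)\to F(V)$. Homology has integral coefficients unless others are indicated.

\begin{theorem}\label{thm:main}
Let $W$ be a subspace of $V$ and let $d\geq0$. The map
\[
H_d(F(W))\to H_d(F(V))
\]
is surjective if $\dim W\geq 4d+3$, and bijective if $\dim W\geq 4d+6$.
\end{theorem}

No assumption is made on Witt indices or on signatures. Thus $W$ may be definite at every real place while $V$ is hyperbolic.

As is usual since the work of Quillen, we let the group act on a complex of tuples of unit vectors. We use only tuples which are very close to a single vector at every real place. Small simplices were used by B\"okstedt, Brun and Dupont~\cite{BBD} to compare the homology of the discrete groups $O(n)$ and $O^1(1,n)$, and theirs is the closest earlier result that we know. For other signatures the topology of $G_V$ changes when a vector is added, which is why we work with $F(V)$. The main step is Proposition~\ref{prop:contraction}. At each real place, $V$ contains a definite part of at least half its dimension. Pushing the vectors of a small tuple in mutually orthogonal directions of that sign turns it into an almost regular simplex, and such simplices can be coned off. This argument does not depend on which sign dominates.

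\medskip

For the first application, let $K_2^+(K)$ be the kernel of the map $K_2(K)\to\bigoplus_{v\text{ real}}\{\pm1\}$ given by the real Hilbert symbols.

\begin{theorem}[Schur multipliers]\label{thm:schur}
Let $K$ be a number field with a real place, and let $V$ be a quadratic space over $K$ with $\dim V\geq14$. There is an exact sequence
\[
0\to K_2^+(K)\to H_2\bigl(\Spin(V)(K)\bigr)\to\pi_1(G_V)\to0 .
\]
In particular, $H_2(\Spin(V)(K))\cong K_2^+(K)$ if $V$ is definite at every real place.
\end{theorem}

A quadratic space of dimension at least five is anisotropic exactly when it is definite at some real place, so the theorem covers all anisotropic spaces of dimension at least $14$ over all number fields. For example, Tate's computation of $K_2(\Q)$, see~\cite[\S11]{MilnorK}, gives
\[
H_2\bigl(\Spin(V)(\Q)\bigr)\cong\bigoplus_{p\text{ odd}}\mathbb F_p^\times
\]
for every definite rational space of dimension at least $14$.

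The case $K=\R$ of Theorem~\ref{thm:main} has the following consequence.

\begin{theorem}[Stable Friedlander--Milnor conjecture]\label{thm:FM}
Let $G$ be one of the compact groups $O(n)$, $U(n)$, $\Sp(n)$, and let $\Gamma$ be $G$ with the discrete topology. Then
\[
H_d(B\Gamma;\Z/m)\to H_d(BG;\Z/m)
\]
is an isomorphism for all $m\geq1$ and all $d<n$. The same holds for $O(r,s)$, $U(r,s)$ and $\Sp(r,s)$ whenever $r+s\geq4d+6$.
\end{theorem}

The method is confined to a stable range. It does not determine the Schur multipliers of anisotropic groups of small rank or of exceptional type, and it says nothing about the Friedlander--Milnor conjecture in higher degrees.

\section{Notation and preliminaries}\label{sec:notation}

Let $V$ be a space of dimension $n$. We write $\Gamma=\Gamma_V$ and $G=G_V$ when there is no risk of confusion. The form satisfies $\langle xa,yb\rangle=\bar a\langle x,y\rangle b$, and $q(x)=\langle x,x\rangle$ is a nondegenerate quadratic form over $K$ in $\delta n$ variables, where $\delta=\dim_KD$. Let $\Sigma$ be the set of real places of $K$, and put
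\[
V_\infty=V\otimes_KK_\infty=\prod_{v\in\Sigma}V_v .
\]

If $K$ is a number field and $n\geq3$, then $\bG_V$ is semisimple and simply connected, so $G$ is connected. If $K=\R$, then $\Gamma$ acts transitively on $G$. In both cases $F(V)$ is connected for $n\geq 3$. Right multiplication by an element of $G$ is a homeomorphism of $F(V)$. For a subspace $T\subset V$, the groups $G_T$ and $G_{T^\perp}$ commute.

\subsection{Facts from topology}\label{sec:topology}
For a map $X\to Y$, we denote by $H_*(Y,X)$ the homology of the mapping cylinder relative to $X$. We will use the following facts.

\begin{enumerate}
\item[T1.] For a map $X_\bullet\to Y_\bullet$ of semi-simplicial topological spaces, the skeletal filtration gives a natural spectral sequence with first page $H_j(Y_k,X_k)$ in bidegree $(k,j)$, converging to $H_{k+j}(|Y_\bullet|,|X_\bullet|)$. Its first differential is the alternating sum of the face maps $\partial_i$; see~\cite{ERW}.

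\item[T2.] Let $X\to Y$ be a map of fibre bundles over a manifold $Z$ which is locally trivial as a map. Suppose that $H_j(Y_z,X_z)=0$ for all $z\in Z$ and all $j<d$. Then $H_j(Y,X)=0$ for $j<d$, and $H_d(Y,X)$ is generated by the images of the groups $H_d(Y_z,X_z)$. This follows from the relative Serre spectral sequence.

\item[T3.] A Serre microfibration with $(m-1)$-connected fibres is $m$-connected; see~\cite[Prop.~2.6]{GRW}, which refines a lemma of Weiss~\cite{Weiss}. The restriction of a fibre bundle to an open subset of its total space is a Serre microfibration. Here $(-1)$-connected means nonempty.
\end{enumerate}

\subsection{Frames}
A {\em frame} of length $k+1$ is a tuple $x=(x_0,\dots,x_k)$ of vectors of $V_\infty$ such that the Gram matrix $A=(\langle x_i,x_j\rangle)$ has its entries in $D\subset D\otimes_K K_\infty$, and every principal submatrix of $A$ is invertible. A frame is {\em rational} if its vectors lie in $V$.

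Let $\Fr(A)$ be the manifold of frames with Gram matrix $A$. By Witt's theorem, it is homogeneous under the isometry group of $V_\infty$. If $k+1<n$, then the $G$-orbits in $\Fr(A)$ are open, and the orbit maps are fibre bundles. The stabilizers in $G$ and $\Gamma$ of a rational frame $\sigma$ are then $G_{\sigma^\perp}$ and $\Gamma_{\sigma^\perp}$.

The next lemma is the only place where the Hasse principle is needed.

\begin{lemma}\label{lem:orbits}
Let $x$ be a frame of length at most $n-3$. The rational frames in $Gx$ form exactly one $\Gamma$-orbit.
\end{lemma}

\begin{proof}
For $K=\R$ there is nothing to prove, so let $K$ be a number field.

We first find a rational frame with the same Gram matrix $A$ as $x$. After a change of basis over $D$ we may assume that $A$ is diagonal, and choose the vectors one at a time. At each step, the restriction of $q$ to the orthogonal complement of the vectors already chosen has at least four variables. It therefore represents the next diagonal entry at all finite and complex places. It does so at the real places by Witt cancellation and the existence of $x$. The Hasse--Minkowski theorem~\cite[\S\S63, 66]{OMeara} supplies the next vector.

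By Witt's theorem, two rational frames with Gram matrix $A$ differ by an isometry of $V$. We may arrange that it has determinant one by modifying it on the orthogonal complement. The same holds over $K_\infty$. If $D\neq K$, this proves the lemma.

Let $D=K$. The group $\SO(V)(K)$ is dense in $\SO(V)(K_\infty)$, as one sees by writing elements as products of reflections. Hence the open orbit $Gx$ contains a rational frame $\sigma$. Suppose that $\sigma'=g\sigma$ is also rational, where $g\in G$, and write $\sigma'=\gamma\sigma$ with $\gamma\in\SO(V)(K)$. Then $g^{-1}\gamma$ acts as an element of $\SO(\sigma^\perp)(K_\infty)$. Since $g$ has trivial spinor norm, the spinor norm of $\gamma$ is positive at every real place at which $\sigma^\perp$ is definite. As $\dim\sigma^\perp\geq3$, there is some $\gamma'\in\SO(\sigma^\perp)(K)$ with the same spinor norm as $\gamma$, by~\cite[101:8]{OMeara}. The element $\gamma\gamma'$ lifts to $\Gamma$ and takes $\sigma$ to $\sigma'$.
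\end{proof}

For a frame $x$ of length at most $n-3$, define
\[
E(x)=\{(g,\sigma):g\in G,\ \sigma\text{ a rational frame},\ gx=\sigma\}\hq\Gamma .
\]
Here and below the set of rational frames is discrete, and $\Gamma$ acts by $\gamma(g,\sigma)=(\gamma g,\gamma\sigma)$. Forgetting $\sigma$ gives a map $E(x)\to F(V)$.

Choose $g_0\in G$ so that $\sigma=g_0x$ is rational. By Lemma~\ref{lem:orbits}, the set of pairs above is $\Gamma\times_{\Gamma_{\sigma^\perp}}G_{\sigma^\perp}g_0$. Hence $h\mapsto(hg_0,\sigma)$ induces a weak equivalence
\begin{equation}\label{eq:fibre}
F(\sigma^\perp)\to E(x).
\end{equation}
Its composite with $E(x)\to F(V)$ is the natural map $F(\sigma^\perp)\to F(V)$ followed by right multiplication by $g_0$. Consequently
\begin{equation}\label{eq:relfibre}
H_*(F(V),E(x))\cong H_*(F(V),F(\sigma^\perp)).
\end{equation}

\section{Construction of a resolution}\label{sec:resolution}

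Let $V=W\perp eD$ have dimension $n\geq4$. Multiplying the form by an element of $K^\times$ does not change any of the groups, so we assume that $q(e)=1$. Put
\[
S=\{x\in V_\infty:q(x)=1\}.
\]
The group $\SO(q)(K)$ is dense in $\SO(q)(K_\infty)$, which acts transitively on $S$. Therefore $S\cap V$ is dense in $S$.

\subsection{Small frames}
A {\em cap} is a set $U=S\cap\prod_vC_v$, where each $C_v\subset V_v$ is an open convex cone which contains $e$ and on which $q$ is positive. Caps are contractible, and they form a basis of neighborhoods of $e$ in $S$.

Let $Z_k(U)$ be the set of frames of length $k+1$ whose vectors lie in $U$, with the topology of the disjoint union
\[
Z_k(U)=\coprod_A\ \Fr(A)\cap U^{k+1}.
\]
Thus the position of a frame may vary continuously, but its Gram matrix may not. Note that $Z_0(U)=U$. Define further
\[
Y_k(U)=\{(g,\sigma):g\in G,\ \sigma\text{ a rational frame},\ g^{-1}\sigma\in Z_k(U)\}
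\]
and $E_k(U)=Y_k(U)\hq\Gamma$. Deleting vectors makes $Z_\bullet(U)$, $Y_\bullet(U)$ and $E_\bullet(U)$ semi-simplicial. The rule $(g,\sigma)\mapsto(g^{-1}\sigma,g)$ induces a semi-simplicial map
\begin{equation}\label{eq:map}
E_\bullet(U)\to Z_\bullet(U)\times F(V).
\end{equation}

\begin{lemma}\label{lem:resolution}
The map $|E_\bullet(U)|\to F(V)$ induces an isomorphism on $H_j$ for $j\leq n-2$.
\end{lemma}

\begin{proof}
For a nonempty open set $\Omega\subset S$, let $X_\bullet(\Omega)$ be the semi-simplicial set of rational frames with vectors in $\Omega$. It is nonempty. We claim that its reduced homology vanishes in degrees at most $n-2$.

A cycle of such a degree involves finitely many frames, each of length at most $n-1$. For a subframe $\sigma$ of one of them, consider the function which sends $u$ to the value of $q$ on the orthogonal projection of $u$ to $\sigma^\perp$. This is a nonzero quadratic form. Being homogeneous, it does not vanish on any nonempty open subset of $S$. Hence there is some $u\in\Omega\cap V$ at which none of these finitely many functions vanishes. Placing $u$ in front of each frame of the cycle gives a chain whose boundary is the cycle. This proves the claim.

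For a singular simplex $\tau:\Delta^j\to G$, put $\Omega_\tau=\bigcap_{t\in\Delta^j}\tau(t)U$. This set is open, because $\Delta^j$ is compact. The singular $j$-simplices of $Y_k(U)$ are the pairs $(\tau,\sigma)$ with $\sigma\in X_k(\Omega_\tau)$. Moreover, $\Omega_\tau$ is nonempty if and only if the image of $\tau$ is contained in one of the sets
\[
\{g\in G:g^{-1}u\in U\},\qquad u\in S\cap V .
\]
These sets form an open cover of $G$, so the simplices with $\Omega_\tau\neq\emptyset$ compute $H_*(G)$. In the double complex of singular chains on $Y_\bullet(U)$, take homology in the variable $k$ first. The claim then gives $H_j(G,|Y_\bullet(U)|)=0$ for $j\leq n-1$. This vanishing passes to homotopy quotients by $\Gamma$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:bundle}
Let $k\leq n-4$. Then $E_k(U)\to Z_k(U)\times F(V)$ is a locally trivial map of bundles over $Z_k(U)$. Its fibre over $x$ is $E(x)\to F(V)$.
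\end{lemma}

\begin{proof}
On a neighborhood of $x$, choose a continuous map $x'\mapsto s(x')\in G$ with $s(x')x=x'$. Over $x'$, the maps $(g,\sigma)\mapsto(gs(x'),\sigma)$ and $g\mapsto gs(x')$ commute with $\Gamma$. They give compatible trivializations of the two sides.
\end{proof}

We put
\[
R_{k,j}(U)=H_j\bigl(Z_k(U)\times F(V),E_k(U)\bigr).
\]
Since $U$ is contractible, Lemma~\ref{lem:bundle} and~\eqref{eq:fibre} show that $F(W)\to E(e)\to E_0(U)$ is a weak equivalence. In particular
\begin{equation}\label{eq:R0}
R_{0,j}(U)\cong H_j(F(V),F(W)),
\end{equation}
compatibly with inclusions of caps.

\section{Deduction of Theorems \ref{thm:schur} and \ref{thm:FM} from Theorem \ref{thm:main}}

In both deductions we embed a given space $V$ in the hyperbolic space $V'=V\perp(-V)$, for which the answer is known.

\begin{proof}[Proof of Theorem~\ref{thm:schur}]
Let $T$ be $V$ or $V'$, and consider the fibre sequence
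\[
F(T)\to B\Gamma_T\to BG_T .
\]
The base is simply connected, and $\pi_3(BG_T)=\pi_2(G_T)=0$. By the Hurewicz theorem, $H_2(BG_T)=\pi_1(G_T)$ and $H_3(BG_T)=0$. The Serre spectral sequence gives an exact sequence
\begin{equation}\label{eq:low1}
H_2(\Gamma_T)\to\pi_1(G_T)\to H_1(F(T))\to H_1(\Gamma_T)\to0 .
\end{equation}
If $H_1(F(T))=0$, it also gives an exact sequence
\begin{equation}\label{eq:low2}
0\to H_2(F(T))\to H_2(\Gamma_T)\to\pi_1(G_T)\to0 .
\end{equation}

The group $\Spin(V')$ is split of type $D_n$, where $n=\dim V$. By the theorems of Steinberg, Moore and Matsumoto~\cite{Moore,Matsumoto}, the group $\Gamma_{V'}$ is perfect and $H_2(\Gamma_{V'})=K_2(K)$. Under this identification, the map to $\pi_1(G_{V'})=\bigoplus_{v\in\Sigma}\{\pm1\}$ is given by the real Hilbert symbols. It is surjective, since $K^\times$ contains elements with any prescribed signs. Therefore~\eqref{eq:low1} and~\eqref{eq:low2} give
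\[
H_1(F(V'))=0\quad\text{and}\quad H_2(F(V'))=K_2^+(K).
\]
As $n\geq14$, Theorem~\ref{thm:main} shows that $F(V)$ has the same homology in these two degrees. Now apply~\eqref{eq:low2} with $T=V$.
\end{proof}

For the second deduction let $K=\R$, so that $D$ is $\R$, $\C$ or $\mathbb H$. Let $V_N$ be the space of signature $(N,N)$. Write $B\Gamma_\infty$ and $BG_\infty$ for the homotopy colimits over $N$ of $B\Gamma_{V_N}$ and $BG_{V_N}$. We need two known results.

\begin{enumerate}
\item[(a)] For every prime $p$, the map $B\Gamma_\infty\to BG_\infty$ induces an isomorphism on homology with coefficients in $\Z/p$. This is the homological form of Karoubi's comparison of algebraic and topological hermitian $K$-theory with finite coefficients~\cite{Karoubi}, which rests on Suslin's theorem~\cite{Suslin}.
\item[(b)] For the discrete groups $O(n)$, $U(n)$ and $\Sp(n)$, the passage from $n$ to $n+1$ induces an isomorphism on $H_d$ for $d<n$. This is~\cite[Thm.~1.5]{Sah}.
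\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:FM}]
Let $F_\infty$ be the homotopy fibre of $B\Gamma_\infty\to BG_\infty$. It is the homotopy colimit of the $F(V_N)$, and is connected. The plus construction $B\Gamma_\infty\to B\Gamma_\infty^+$ is an acyclic map, so $F_\infty$ has the homology of the fibre of $B\Gamma_\infty^+\to BG_\infty$. The latter is a map of infinite loop spaces under orthogonal sum. Hence $\pi_1(BG_\infty)$ acts trivially on the homology of $F_\infty$.

Suppose that $j>0$ is minimal with $H_j(F_\infty;\Z/p)\neq0$. The Serre spectral sequence then identifies this group with $H_{j+1}(BG_\infty,B\Gamma_\infty;\Z/p)$, which vanishes by~(a). It follows that $\widetilde H_*(F_\infty;\Z/m)=0$ for every $m\geq1$.

Now let $V$ have signature $(r,s)$ with $r+s\geq4d+6$. It embeds in $V_N$ for all large $N$. By Theorem~\ref{thm:main} and universal coefficients,
\[
\widetilde H_j(F(V);\Z/m)\cong\widetilde H_j(F_\infty;\Z/m)=0\qquad\text{for }j\leq d .
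\]
Therefore $H_j(BG_V,B\Gamma_V;\Z/m)=0$ for $j\leq d+1$. This proves the second assertion, and it proves the first for $n\geq4d+6$.

Finally, let $d<n$. For the compact groups, increasing $n$ does not change $H_d(B\Gamma;\Z/m)$, by~(b). It does not change $H_d(BG;\Z/m)$ either, since the fibre of the stabilization map is a sphere of dimension at least $n$. The first assertion follows.
\end{proof}

\section{Contraction of small frames}\label{sec:contraction}

We return to the notation of \S\ref{sec:resolution}. The aim of this section is to show that $|Z_\bullet(U)|$ has the homology of a point in a range of degrees, provided that the cap is allowed to grow.

\begin{proposition}\label{prop:contraction}
Let $n\geq4d+3$, and let $U'$ be a cap. There is a cap $U\subset U'$ with the following property. For every CW complex $X$, the map
\[
H_d(|Z_\bullet(U)|\times X)\to H_d(|Z_\bullet(U')|\times X)
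\]
vanishes on the kernel of the projection to $H_d(X)$.
\end{proposition}

\subsection{The dominant sign}
For $v\in\Sigma$, diagonalize the real quadratic form $q$ on $V_v$ with entries $\pm1$, and let $\|\cdot\|$ be the corresponding Euclidean norm. There are a sign $s_v$ and a real subspace $P_v\subset V_v$ such that
\[
\dim_\R P_v\geq\delta n/2\quad\text{and}\quad s_vq=\|\cdot\|^2\text{ on }P_v .
\]
Put $s=(s_v)\in K_\infty$. In this section, an inequality involving elements of $V_\infty$ or $K_\infty$ is meant to hold at each $v\in\Sigma$.

\begin{lemma}\label{lem:sphere}
Let $n\geq4d+3$ and $0\leq k\leq d$. Let $L\subset V_\infty$ be the orthogonal complement of at most $2k+1$ vectors. Let $\kappa\in K_\infty$ satisfy $s\kappa>0$, and let $M\geq2$. Then
\[
\{w\in L:q(w)=\kappa,\ \|w\|^2<M|\kappa|\}
\]
is $(d-k-1)$-connected.
\end{lemma}

\begin{proof}
The set is a product over $v\in\Sigma$. Radial projection identifies the factor at $v$ with the set of rays of $L_v$ on which the quadratic form $Ms_vq-\|\cdot\|^2$ is positive. This set is homotopy equivalent to $S^{\rho-1}$, where $\rho$ is the positive index of that form on $L_v$. The form is positive definite on $P_v$, and $L_v$ has real codimension at most $\delta(2k+1)$. Hence
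\[
\rho\geq\delta(n/2-2k-1)>2(d-k).
\]
Thus $\rho\geq d-k+1$, as required.
\end{proof}

\subsection{Pushing a frame outwards}\label{sec:push}
Define constants depending only on $d$ by
\[
M_d=2,\qquad M_{k-1}=2(d+1)\bigl(2\sqrt{M_k}+8\bigr)^2\quad(1\leq k\leq d).
\]
Given $U'$, fix $0<\eta\leq1/8$ so small that $\sqrt\eta\,\|e\|\leq1/4$ and
\begin{equation}\label{eq:eta}
\bigl\{z\in S:\|z-e\|\leq(2\sqrt{M_0}+4)\sqrt\eta\bigr\}\subset U' .
\end{equation}
Put
\[
\Lambda=\{\lambda\in K_\infty:\lambda>0,\ \eta\leq s(1-\lambda^2)\leq2\eta\}.
\]
This set is compact and has nonempty interior, so it contains infinitely many elements of $K$. For $\lambda\in\Lambda$ we write $\vare=1-\lambda^2$. Note that $3/4\leq\lambda^2\leq5/4$ and $|\lambda-1|\leq2\eta$.

Let $k\leq d$ and $\lambda\in\Lambda$. Let $x_0,\dots,x_k\in S$ have Gram matrix $A$, and let $w_0,\dots,w_k\in V_\infty$ satisfy $\|w_j\|\leq2\sqrt\eta$. Put
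\[
x_j'=\lambda x_j+w_j,\qquad A'=\lambda^2A+\vare I .
\]
Let $\one$ be the column vector with all entries equal to $1$. When $A'$ is invertible, put
\[
\alpha=\lambda A'^{-1}\one,\qquad b=\sum_{j=0}^kx_j'\alpha_j,\qquad\kappa=1-\lambda^2\,\one^tA'^{-1}\one .
\]
Since $A'$ is hermitian, $\kappa$ belongs to $K_\infty$.

\begin{lemma}\label{lem:estimates}
There is a cap $U\subset U'$ such that, for all data as above with $x_0,\dots,x_k\in U$, the matrix $A'$ is invertible and
\begin{equation}\label{eq:estimates}
\frac{\eta}{2(d+1)}<s\kappa<4\eta,\qquad\|x_j'-e\|<4\sqrt\eta,\qquad\|b-e\|<4\sqrt\eta .
\end{equation}
\end{lemma}

\begin{proof}
The conclusions are open conditions, and $\lambda$ and the $w_j$ range over compact sets. It is therefore enough to check them for $x_0=\dots=x_k=e$.

In this case $A'=\lambda^2\one\one^t+\vare I$. Its eigenvalues are among $\vare$ and $1+k\lambda^2$, and the latter has eigenvector $\one$. So $A'$ is invertible, and
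\[
\alpha_j=\frac{\lambda}{1+k\lambda^2},\qquad\kappa=\frac{\vare}{1+k\lambda^2},\qquad b=(1-\kappa)e+\frac{\lambda}{1+k\lambda^2}\sum_jw_j .
\]
We have $\frac34(k+1)\leq1+k\lambda^2\leq\frac54(k+1)$. This gives $4\eta/(5(d+1))\leq s\kappa\leq2\eta$, and
\[
\|x_j'-e\|\leq2\eta\|e\|+2\sqrt\eta,\qquad\|b-e\|\leq2\eta\|e\|+3\sqrt\eta .
\]
Since $2\eta\|e\|\leq\sqrt\eta/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contraction}]
Let $U$ be as in Lemma~\ref{lem:estimates}, and let $a\in H_d(|Z_\bullet(U)|\times X)$ project to zero in $H_d(X)$. The class $a$ is carried by the $d$-skeleton and by finitely many Gram matrices. So there is a finite set $\mathcal A$ of Gram matrices of frames, of size at most $d+1$ and closed under passage to principal submatrices, such that $a$ comes from $|Z^{\mathcal A}_\bullet|\times X$. Here $Z^{\mathcal A}_\bullet\subset Z_\bullet(U)$ consists of the frames whose Gram matrix lies in $\mathcal A$.

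We will construct a map $\widetilde Z_\bullet\to Z^{\mathcal A}_\bullet$ through which $a$ lifts, and whose composite with the inclusion in $Z_\bullet(U')$ is null-homotopic. The construction depends on an element $\lambda\in\Lambda\cap K$. Finitely many values of $\lambda$ will be excluded in Step~3.

\medskip

{\em Step 1: definition of $\widetilde Z_\bullet$.} For $k\leq d$, let $\widetilde Z_k$ be the set of triples $(x,w,c)\in Z_k^{\mathcal A}\times V_\infty^{k+1}\times S$ satisfying the following conditions, in the notation of \S\ref{sec:push}.
\begin{enumerate}
\item[(i)] The $w_j$ are orthogonal to each other and to all the $x_i$. Moreover, $q(w_j)=\vare$ and $\|w_j\|^2<2|\vare|$.
\item[(ii)] $\langle x_j',c\rangle=\lambda$ for all $j$, and $\|c-b\|^2<M_k|\kappa|$.
\end{enumerate}
For $k>d$ let $\widetilde Z_k$ be empty.

Under (i) we have $\|w_j\|\leq2\sqrt\eta$, so Lemma~\ref{lem:estimates} applies. The Gram matrix of $x'=(x_0',\dots,x_k')$ is $A'$, and in particular $x_j'\in S$. Also $\langle x_j',b\rangle=\lambda$ and $q(b)=1-\kappa$. Thus, writing $c=b+y$, the conditions on $c$ amount to
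\begin{equation}\label{eq:y}
y\perp x_0',\dots,x_k',\qquad q(y)=\kappa,\qquad\|y\|^2<M_k|\kappa| .
\end{equation}
By~\eqref{eq:estimates} we have $\|y\|<2\sqrt{M_k\eta}$. It follows from~\eqref{eq:eta} that $c$ and the $x_j'$ lie in $U'$.

The $i$-th face map deletes $x_i$ and $w_i$ and keeps $c$. To see that it takes values in $\widetilde Z_{k-1}$, only the inequality in (ii) has to be checked. Let $b^-$ and $\kappa^-$ be the quantities attached to the face. By~\eqref{eq:estimates},
\[
\|c-b^-\|^2<\bigl(2\sqrt{M_k}+8\bigr)^2\eta<M_{k-1}|\kappa^-| .
\]
Hence $\widetilde Z_\bullet$ is semi-simplicial, and $(x,w,c)\mapsto x$ is a semi-simplicial map.

\medskip

{\em Step 2: lifting the class.} Factor $\widetilde Z_k\to Z_k^{\mathcal A}$ by forgetting $c,w_k,\dots,w_0$ in turn. By (i) and~\eqref{eq:y}, the fibre of each of these maps is a set of the kind considered in Lemma~\ref{lem:sphere}. In each case $L$ is the orthogonal complement of a tuple whose Gram matrix is invertible and locally constant. These complements form a locally trivial bundle of quadratic spaces, and $\vare$ and $\kappa$ are locally constant. So each of the maps is the restriction of a bundle of quadrics to an open subset.

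By T3, the map $\widetilde Z_k\to Z_k^{\mathcal A}$ is $(d-k)$-connected. Hence
\[
H_j(Z_k^{\mathcal A}\times X,\widetilde Z_k\times X)=0\qquad\text{for }j+k\leq d .
\]
By T1, the class $a$ is the image of some $\tilde a\in H_d(|\widetilde Z_\bullet|\times X)$.

\medskip

{\em Step 3: a null-homotopy.} To $(x,w,c)\in\widetilde Z_k$ associate the tuples
\begin{equation}\label{eq:prism}
(x_0,\dots,x_i,x_i',\dots,x_k')\quad(0\leq i\leq k)\qquad\text{and}\qquad(x_0',\dots,x_k',c).
\end{equation}
Their vectors lie in $U'$. The diagonal entries of their Gram matrices equal $1$, and the other entries are given by
\[
\langle x_i,x_j\rangle=A_{ij},\quad\langle x_i,x_j'\rangle=\lambda A_{ij},\quad\langle x_i',x_j'\rangle=\lambda^2A_{ij},\quad\langle x_j',c\rangle=\lambda .
\]
These entries lie in $D$ and depend only on $A$ and $\lambda$.

Regard a principal submatrix of one of these Gram matrices as a polynomial in $\lambda$. At $\lambda=0$ it is the block sum of a principal submatrix of $A$ and an identity matrix, so it is invertible. It is therefore invertible for all but finitely many $\lambda\in K$. Since $\mathcal A$ is finite, we may choose $\lambda\in\Lambda\cap K$ so that all the tuples~\eqref{eq:prism} are frames. Their Gram matrices are locally constant on $\widetilde Z_k$, so they define continuous maps $\widetilde Z_k\to Z_{k+1}(U')$.

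The first $k+1$ tuples in~\eqref{eq:prism} are the simplices of the standard triangulation of $\Delta^k\times[0,1]$. They give a homotopy between the two maps $|\widetilde Z_\bullet|\to|Z_\bullet(U')|$ defined by $x$ and by $x'$. The last tuple is the cone on $x'$ with apex $c$, and $c$ is preserved by the face maps. It gives a homotopy from the map defined by $x'$ to the map
\[
|\widetilde Z_\bullet|\to Z_0(U')=U'
\]
defined by $c$. As $U'$ is contractible, $|\widetilde Z_\bullet|\to|Z_\bullet(U')|$ is null-homotopic.

\medskip

It follows that the image of $\tilde a$ in $H_d(|Z_\bullet(U')|\times X)$ is the product of a point with the projection of $\tilde a$ to $H_d(X)$. This projection is zero, which proves the proposition.
\end{proof}

\section{Relative homology of the map \texorpdfstring{$F(W)\to F(V)$}{F(W) to F(V)}}\label{sec:induction}

Theorem~\ref{thm:main} follows from the two statements below, which we prove by a joint induction. Each is asserted for all spaces $V$ and all subspaces $W$.
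\begin{enumerate}
\item[$(\mathrm A_d)$] If $\dim W\geq4d+3$, then $H_j(F(V),F(W))=0$ for all $j\leq d$.
\item[$(\mathrm B_d)$] If $\dim W\geq4d+6$, then $H_d(F(W))\to H_d(F(V))$ is injective.
\end{enumerate}
Since $W^\perp$ has an orthogonal basis, it is enough to prove either statement when $W$ has codimension one. We may then use the notation of \S\ref{sec:resolution}.

\begin{lemma}\label{lem:generation}
Let $d\geq1$ and $n\geq4d+3$, and assume $(\mathrm A_j)$ for all $j<d$. Let $U'$ be a cap. Then $R_{0,d}(U')$ is generated by the classes $\partial_0r-\partial_1r$, where $x\in Z_1(U')$ and $r\in R_{1,d}(U')$ comes from $H_d(F(V),E(x))$.
\end{lemma}

\begin{proof}
For a cap $U$, apply T1 to~\eqref{eq:map}. We get a spectral sequence with first page $R_{k,j}(U)$ which converges to
\[
\mathcal H_{k+j}(U)=H_{k+j}\bigl(|Z_\bullet(U)|\times F(V),|E_\bullet(U)|\bigr).
\]
By Lemma~\ref{lem:resolution}, the composite
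\[
|E_\bullet(U)|\to|Z_\bullet(U)|\times F(V)\to F(V)
\]
induces an isomorphism on homology in degrees at most $d$. So the first map is split injective on homology in these degrees, and there is an isomorphism
\[
\mathcal H_d(U)\cong\ker\bigl(H_d(|Z_\bullet(U)|\times F(V))\to H_d(F(V))\bigr),
\]
natural in $U$.

Choose $U\subset U'$ as in Proposition~\ref{prop:contraction}. Then $\mathcal H_d(U)\to\mathcal H_d(U')$ is zero. On the other hand, $R_{0,d}(U)\to R_{0,d}(U')$ is an isomorphism by~\eqref{eq:R0}. Hence the edge map $R_{0,d}(U')\to\mathcal H_d(U')$ is zero. In other words, in the spectral sequence for $U'$, all of $R_{0,d}(U')$ is killed by differentials. These start in the bidegrees $(k,d-k+1)$ with $1\leq k\leq d+1$.

Let $2\leq k\leq d+1$. The orthogonal complement of a rational frame of length $k+1$ has dimension
\[
n-k-1\geq4d+2-k\geq4(d-k+1)+3 .
\]
In particular $k\leq n-4$. By $(\mathrm A_{d-k+1})$ and~\eqref{eq:relfibre}, we have $H_j(F(V),E(x))=0$ for all $x\in Z_k(U')$ and $j\leq d-k+1$. Lemma~\ref{lem:bundle} and T2 now give $R_{k,d-k+1}(U')=0$.

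Therefore $\partial_0-\partial_1:R_{1,d}(U')\to R_{0,d}(U')$ is surjective. Since $n-2\geq4(d-1)+3$, statement $(\mathrm A_{d-1})$ gives $H_j(F(V),E(x))=0$ for all $x\in Z_1(U')$ and $j<d$. By T2, the group $R_{1,d}(U')$ is generated by classes coming from the fibres.
\end{proof}

\begin{lemma}\label{lem:faces}
Under the assumptions of Lemma~\ref{lem:generation}, let $x\in Z_1(U')$. The two face maps induce the same homomorphism
\[
H_{d-1}(E(x))\to H_{d-1}(E_0(U')).
\]
\end{lemma}

\begin{proof}
Choose $g_0\in G$ so that $\sigma=(u_0,u_1)=g_0x$ is rational, and choose a subspace $T\subset V$ of dimension $4$ containing $u_0$ and $u_1$. We have $\dim T^\perp=n-4\geq4(d-1)+3$. By $(\mathrm A_{d-1})$ and~\eqref{eq:fibre}, the map $H_{d-1}(F(T^\perp))\to H_{d-1}(E(x))$ is surjective. It thus suffices to show that the maps
\[
\varphi_i:G_{T^\perp}\to Y_0(U'),\qquad\varphi_i(h)=(hg_0,u_i)\quad(i=0,1),
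\]
induce homotopic maps $F(T^\perp)\to E_0(U')$.

For $0\leq t\leq1$, let $u_t\in S$ be obtained from $(1-t)u_0+tu_1$ by rescaling by a positive number at each place. By the convexity in the definition of a cap, $u_t$ is defined and belongs to $T_\infty\cap g_0U'$. Lift this path to a path $\gamma_t\in G_T$ with $\gamma_0=1$ and $\gamma_tu_0=u_t$.

We may arrange that $\gamma_1\in\Gamma_T$. This is automatic if $K=\R$. If $K$ is a number field, Lemma~\ref{lem:orbits} applied to $T$ gives some $\gamma\in\Gamma_T$ with $\gamma u_0=u_1$. The stabilizer of $u_0$ in $G_T$ is connected, so we can multiply $\gamma_t$ on the right by a path in this stabilizer to make it end at $\gamma$.

Now put
\[
\psi_t(h)=(h\gamma_t^{-1}g_0,\ u_0),\qquad h\in G_{T^\perp}.
\]
Since $(h\gamma_t^{-1}g_0)^{-1}u_0=g_0^{-1}u_t\in U'$, this is a $\Gamma_{T^\perp}$-equivariant homotopy of maps to $Y_0(U')$. It starts at $\varphi_0$. As $\gamma_1$ commutes with $G_{T^\perp}$, it ends at $\psi_1=\gamma_1^{-1}\varphi_1$. Finally, $\gamma_1$ belongs to $\Gamma$ and centralizes $\Gamma_{T^\perp}$, so $\gamma_1^{-1}\varphi_1$ and $\varphi_1$ induce homotopic maps of homotopy quotients.
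\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement $(\mathrm A_0)$ holds because $F(V)$ is connected. Let $d\geq1$, and assume $(\mathrm A_j)$ for all $j<d$. We prove $(\mathrm B_{d-1})$ and then $(\mathrm A_d)$. In each case let $W$ have codimension one in $V$, let $n=\dim V$, and fix a cap $U'$.

\medskip

{\em Proof of $(\mathrm B_{d-1})$.} Here $\dim W\geq4d+2$, so $n\geq4d+3$. Recall that $F(W)\to E_0(U')$ is a weak equivalence. The kernel of $H_{d-1}(F(W))\to H_{d-1}(F(V))$ is therefore the image of the connecting homomorphism
\[
R_{0,d}(U')\to H_{d-1}(E_0(U')).
\]
By Lemma~\ref{lem:generation}, this image is generated by classes of the form $\partial_0z-\partial_1z$ with $z\in H_{d-1}(E(x))$ and $x\in Z_1(U')$. These classes vanish by Lemma~\ref{lem:faces}.

\medskip

{\em Proof of $(\mathrm A_d)$.} Here $n\geq4d+4$. By $(\mathrm A_{d-1})$ and~\eqref{eq:R0}, it remains to show that $R_{0,d}(U')=0$.

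Let $x\in Z_1(U')$, and let $\sigma\in Gx$ be rational. Then $\dim\sigma^\perp=n-2\geq4d+2$. By $(\mathrm B_{d-1})$ and~\eqref{eq:fibre}, the map $H_{d-1}(E(x))\to H_{d-1}(F(V))$ is injective. Hence every $r\in H_d(F(V),E(x))$ is the image of some $f\in H_d(F(V))$. The classes $\partial_0r$ and $\partial_1r$ are then the images in $R_{0,d}(U')$ of
\[
\{x_1\}\times f\quad\text{and}\quad\{x_0\}\times f\ \in H_d(U'\times F(V)).
\]
These two classes are equal, because $U'$ is connected. Lemma~\ref{lem:generation} now gives $R_{0,d}(U')=0$.

\medskip

Thus $(\mathrm A_d)$ and $(\mathrm B_d)$ hold for every $d\geq0$. The first gives the surjectivity asserted in the theorem, and the second gives the injectivity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} M.~B\"okstedt, M.~Brun, and J.~Dupont, \emph{Homology of $O(n)$ and $O^1(1,n)$ made discrete: an application of edgewise subdivision}, J. Pure Appl. Algebra \textbf{123} (1998), 131--152.

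\bibitem{BY} A.~Borel and J.~Yang, \emph{The rank conjecture for number fields}, Math. Res. Lett. \textbf{1} (1994), 689--699.

\bibitem{BD} J.-L.~Brylinski and P.~Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{94} (2001), 5--85.

\bibitem{Collinet} G.~Collinet, \emph{Homology stability for unitary groups over $S$-arithmetic rings}, J. K-Theory \textbf{8} (2011), 293--322.

\bibitem{Deodhar} V.~V.~Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. \textbf{100} (1978), 303--386.

\bibitem{DPS} J.~L.~Dupont, W.~Parry, and C.-H.~Sah, \emph{Homology of classical Lie groups made discrete, II}, J. Algebra \textbf{113} (1988), 215--260.

\bibitem{ERW} J.~Ebert and O.~Randal-Williams, \emph{Semisimplicial spaces}, Algebr. Geom. Topol. \textbf{19} (2019), 2099--2150.

\bibitem{GRW} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. \textbf{31} (2018), 215--264.

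\bibitem{Karoubi} M.~Karoubi, \emph{Relations between algebraic $K$-theory and Hermitian $K$-theory}, J. Pure Appl. Algebra \textbf{34} (1984), 259--263.

\bibitem{Kneser} M.~Kneser, \emph{Orthogonale Gruppen \"uber algebraischen Zahlk\"orpern}, J. Reine Angew. Math. \textbf{196} (1956), 213--220.

\bibitem{Matsumoto} H.~Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 1--62.

\bibitem{MilnorK} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Stud., vol.~72, Princeton Univ. Press, 1971.

\bibitem{Milnor} J.~Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983), 72--85.

\bibitem{Moore} C.~C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{35} (1968), 157--222.

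\bibitem{OMeara} O.~T.~O'Meara, \emph{Introduction to quadratic forms}, Grundlehren Math. Wiss., vol.~117, Springer, 1963.

\bibitem{OpenAI} OpenAI, \emph{The Margulis--Platonov conjecture over number fields}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{PR} G.~Prasad and A.~S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{84} (1996), 91--187.

\bibitem{Sah} C.-H.~Sah, \emph{Homology of classical Lie groups made discrete, I. Stability theorems and Schur multipliers}, Comment. Math. Helv. \textbf{61} (1986), 308--347.

\bibitem{Suslin} A.~A.~Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra \textbf{34} (1984), 301--318.

\bibitem{Vogtmann} K.~Vogtmann, \emph{A Stiefel complex for the orthogonal group of a field}, Comment. Math. Helv. \textbf{57} (1982), 11--21.

\bibitem{Weiss} M.~Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. \textbf{7} (2005), 185--195.

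\end{thebibliography}

\end{document}
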